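\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\F}{\mathbb{F}_2}
\newcommand{\wt}{\mathrm{wt}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\AL}{\mathrm{AL}}
\newcommand{\Amp}{\mathrm{Amp}}

\title{Explicit good codes with optimal encoding circuits,\\ and good codes with almost-linear decoding circuits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give explicit asymptotically good codes whose encoding circuits have the optimal number of wires, up to a constant factor, at every constant depth $d\ge5$. We also give explicit encoders with $O(n)$ wires and inverse-Ackermann depth. These tradeoffs were determined by G\'al, Hansen, Kouck\'y, Pudl\'ak and Viola, and by Drucker and Li, but were previously attained only by probabilistic constructions.

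We then construct good codes that are encoded and decoded by Boolean circuits of size $O(n\log^*n)$. To our knowledge, the best previous decoding circuits had size $O(n\log n)$, even for codes that a RAM decodes in linear time. We do not reach linear size for a constant fraction of errors, but we do reach it for $n/\log\cdots\log n$ errors, with any fixed number of logarithms.

Both constructions follow the strategy that Kopparty, Meir, Ron-Zewi and Saraf introduced for local codes: solve the problem at sub-constant relative distance, and then amplify the distance using expanders of super-constant degree. Over alphabets of constant size, our good codes approach the Singleton bound.
\end{abstract}

\section{Introduction}

A family of codes is \emph{good} if its rate and relative distance are bounded away from zero. Two basic measures of its complexity are the following, where $n$ is the message length.
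\begin{itemize}
\item The number of wires in an \textsf{encoding circuit} of a given depth, with gates of unbounded fan-in.
\item The number of gates in a \textsf{decoding circuit}, which is a Boolean circuit of fan-in two that recovers the message after a constant fraction of worst-case errors.
\end{itemize}

For encoding, the existential question is well understood. Gelfand, Dobrushin and Pinsker~\cite{GDP73} proved that linear size is possible, and Spielman~\cite{Spi96} achieved it explicitly with logarithmic depth. Let $\lambda_1(n)=\lceil\log n\rceil$, and let $\lambda_{k+1}(n)$ be the number of applications of $\lambda_k$ needed to bring $n$ down to at most $1$. Thus $\lambda_2=\log^*$. G\'al, Hansen, Kouck\'y, Pudl\'ak and Viola~\cite{GHKPV13} proved that for every fixed $k\ge2$, the least number of wires that encode a good code in depth $2k$ or $2k+1$ is $\Theta(n\lambda_k(n))$. Their lower bound allows arbitrary gates. Drucker and Li~\cite{DL23} showed that the least depth that admits linear size is an inverse-Ackermann function of $n$. The upper bounds in both works use random unbalanced expanders of constant degree, for which no explicit construction is known. As far as we know, it has remained open whether explicit codes attain these bounds.

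Decoding is less well understood. Expander codes~\cite{SS96} and Spielman's codes~\cite{Spi96} are decoded in linear time on a RAM, but their decoding circuits have size $O(n\log n)$. The RAM saves time by visiting only the places where errors remain. A circuit does not know those places in advance, and pays for all $n$ positions in each of $\log n$ rounds. Whether any good code has a decoding circuit of linear size is open, and we know of no earlier bound below $n\log n$, even a non-explicit one.

In this work we settle the explicit encoding problem for all depths $d\ge5$ and for linear size. We also come within a factor of $\log^*n$ of settling the decoding problem. We begin with the binary statements. Let $\alpha(n)$ be the least $k\ge2$ with $\lambda_k(n)\le3$.

\begin{theorem}[Explicit encoders of optimal size and depth]\label{thm:enc}
For every $r\in(0,1)$ there are constants $\delta,C>0$ such that the following holds for all sufficiently large $n$ and all $k\ge2$. A deterministic $\poly(n)$-time algorithm constructs an XOR circuit that
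\begin{enumerate}
\item encodes a binary linear code of dimension $n$, rate at least $r$ and relative distance at least $\delta$;
\item has depth at most $\max\{2k,5\}$ and at most $Cn\lambda_k(n)$ wires.
\end{enumerate}
In particular, depth $\max\{2\alpha(n),5\}$ is achieved with $O(n)$ wires.
\end{theorem}

\begin{theorem}[Decoders of almost-linear size]\label{thm:dec}
For every $r\in(0,1)$ there are $\delta>0$ and, for all sufficiently large $n$, an explicit binary linear code of dimension $n$ and rate at least $r$ that is encoded, and decoded from a $\delta$ fraction of errors, by Boolean circuits of size $O(n\log^*n)$ and polylogarithmic depth.
\end{theorem}

The factor $\log^*n$ disappears if the fraction of errors tends to zero, even very slowly. We write $\log^{(j)}$ for the $j$-fold logarithm.

\begin{theorem}[Decoders of linear size]\label{thm:lin}
For every fixed $j\ge1$ there are explicit binary linear codes of dimension $n$ and rate $1-o(1)$ that are encoded, and decoded from $n/\log^{(j)}n$ errors, by Boolean circuits of size $O(n)$.
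\end{theorem}

Over larger alphabets, the first two results hold with a nearly optimal tradeoff between rate and distance. The circuits still operate on bits.

\begin{theorem}[Approaching the Singleton bound]\label{thm:singleton}
For every $r\in(0,1)$ and $0<\varepsilon<1-r$, there are $\F$-linear codes over alphabets of constant size for which Theorem~\ref{thm:enc} holds with $\delta=1-r-\varepsilon$, and Theorem~\ref{thm:dec} holds with $\delta=(1-r-\varepsilon)/2$.
\end{theorem}

\begin{remark}
The codes in Theorems~\ref{thm:enc} and~\ref{thm:dec} are different. In particular, the encoder in Theorem~\ref{thm:dec} is larger than Spielman's by a factor of $\log^*n$.
\end{remark}

\paragraph{Amplification from sub-constant distance.}
Alon and Luby~\cite{AL96} amplify the distance of a code by encoding short blocks separately and redistributing the resulting symbols along the edges of an expander. Guruswami and Indyk~\cite{GI05} used this to approach the Singleton bound in linear time on a RAM. In those works the expander has constant degree. Kopparty, Meir, Ron-Zewi and Saraf~\cite{KMRS15} let the degree grow. They observed that local correction and testing are much cheaper at relative distance $1/K=o(1)$, and that the cost of amplifying from $1/K$ to a constant depends on $K$ rather than on $n$. We apply this strategy to circuit size.

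\paragraph{Our approach.}
Sub-constant distance helps circuits because sparse vectors can be compressed. A vector of density $1/\poly(L)$ can be shortened by a factor of $L$ at linear cost, and after that we can afford $L$ operations per remaining bit.

For encoding, this gives an explicit circuit of linear size and depth five for relative distance $1/K^*$, where $K^*$ is quasi-polylogarithmic in $n$. We then amplify from $1/K^*$. The pseudorandom objects needed for this step are either known explicitly or so small that exhaustive search finds them in polynomial time.

For decoding, compression lets us store the errors as a list of addresses and run a standard decoder on that list. This corrects a $1/\poly\log B$ fraction of errors in a block of length $B$ with $O(B)$ gates. We place these block decoders on the vertices of an expander of degree $B$. A single pass of linear size then lowers the density of errors from $1/\poly\log B$ to $B^{-\Omega(1)}$. The next pass can use an exponentially larger $B$, so $O(\log^*n)$ passes suffice.

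\paragraph{Other ideas that we use.}
The recursion over ranges of weights in Section~\ref{sec:boost} follows~\cite{GHKPV13,DL23}, and goes back to the superconcentrators of~\cite{DDPW83}. Placing a small gadget on the vertices of a spectral expander is the method of Tanner~\cite{Tan81} and of Alon and Capalbo~\cite{AC02}. The alternating decoder in Section~\ref{sec:dec} is Z\'emor's~\cite{Zem01}, and protecting check bits recursively is Spielman's idea~\cite{Spi96}. Our assignment of errors to vertices resembles Pippenger's self-routing~\cite{Pip96}. Circuits that exploit sparsity in a related way were built for compaction by Asharov, Lin and Shi~\cite{ALS22}, whose bounds also involve $\log^*n$, and for multiselection by Holmgren and Rothblum~\cite{HR24}.

\paragraph{Organization of this paper.}
Section~\ref{sec:prelim} collects the tools. The encoders are constructed in Section~\ref{sec:enc} and the decoders in Section~\ref{sec:dec}. Section~\ref{sec:open} lists what remains open.

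\section{Preliminaries}\label{sec:prelim}

Logarithms are in base $2$. The Hamming weight of $x$ is $\wt(x)$, and its \emph{density} is its weight divided by its length. An object is \emph{explicit} if it can be constructed deterministically in polynomial time. A number is \emph{round} if it is a power of $64$; every round number is a square. We write
\[
\ell(K)=2^{(\log\log 16K)^3},
\]
so that $\log K\le\ell(K)=K^{o(1)}$.

By induction on $k$, each $\lambda_k$ is nondecreasing and $\lambda_{k+1}\le\lambda_k\le\lambda_1$. For $k\ge2$ and $K\ge2$ we have $\lambda_k(K)=1+\lambda_k(\lambda_{k-1}(K))$. Since $\lceil\log K^2\rceil\le K$ for $K\ge4$, this gives
\begin{equation}\label{eq:square}
\lambda_k(K^2)\le\lambda_k(K)+1\qquad(k\ge2,\ K\ge4).
\end{equation}
It also gives $\lambda_{k+1}(n)\le1+\log^*\lambda_k(n)<\lambda_k(n)$ whenever $\lambda_k(n)\ge4$. Hence $\alpha(n)=O(\log^*n)$.

\subsection{Codes and circuits}

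\begin{fact}[Justesen~\cite{Jus72}]\label{fact:jus}
There is a constant $\delta_0\in(0,1/2]$ such that for every $b\ge1$ there is an explicit linear code $J_b:\F^b\to\F^{64b}$ of relative distance at least $\delta_0$.
\end{fact}

An \emph{XOR circuit} has parity gates of unbounded fan-in. Its depth is the length of its longest path, and each output is a gate. A linear map is \emph{$q$-sparse} if every row and every column of its matrix has weight at most $q$. Such a map can be applied before or after an XOR circuit without adding depth, by substituting it into the adjacent gates. We call this \emph{folding}. Folding before the circuit multiplies by at most $q$ the number of wires that leave the inputs. Folding after it multiplies by at most $q+1$ the number of wires that enter the outputs.

A \emph{Boolean circuit} has fan-in two, and its size is its number of gates.

\subsection{Expander graphs}

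\begin{fact}[{\cite{GG81}; see \cite[Theorem 8.2]{HLW06}}]\label{fact:exp}
For every square $m$ and round $\Delta\ge64$, there is an explicit $\Delta$-regular bipartite multigraph $G_{m,\Delta}$ with $m$ vertices on each side and normalized second singular value at most $\sigma=\Delta^{-1/20}$. Its edges are labeled by $[\Delta]$, and each label forms a perfect matching. For constant $\Delta$, these matchings and their inverses have Boolean circuits of size $\poly\log m$.
\end{fact}

To obtain this graph for $\Delta=64^j$, take walks of length $2j$ in the $8$-regular Margulis graph, whose nontrivial eigenvalues are at most $5\sqrt2$ in absolute value. We identify $\F^{m\Delta}$ with the functions on the edges of $G_{m,\Delta}$. The \emph{star} of a vertex $v$ is its set of edges, and $x|_v\in\F^\Delta$ is the restriction of $x$ to that star.

By the expander mixing lemma~\cite{HLW06}, vertex sets of densities $\beta$ and $\beta'$ on opposite sides span at most a
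\begin{equation}\label{eq:mix}
\beta\beta'+\sigma\sqrt{\beta\beta'}
\end{equation}
fraction of the edges. The following is immediate from this bound.

\begin{lemma}\label{lem:sampler}
Let $T$ be a set of density $\beta$ on one side of $G_{m,\Delta}$, and let $\theta>0$. The vertices on the other side that send at least a $\beta+\theta$ fraction of their edges into $T$ have density at most $\sigma^2\beta/\theta^2$. In particular, if $\beta\le\kappa/2$, the vertices that send more than $\kappa\Delta$ edges into $T$ have density at most $4\sigma^2\beta/\kappa^2$.
\end{lemma}

We also use explicit lossless expanders whose degree depends only on the imbalance.

\begin{fact}[{Capalbo, Reingold, Vadhan and Wigderson~\cite[Theorem 7.3]{CRVW02}}]\label{fact:crvw}
There is a constant $c_0$ such that for all powers of two $T\le n$ there is an explicit linear map $P:\F^n\to\F^{n/T}$ with columns of weight at most $\ell(T)^{c_0}$, and with $\wt(Px)\ge\wt(x)$ whenever $\wt(x)\le n/(T\ell(T)^{c_0})$.
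\end{fact}

The cited theorem, with error $1/4$, gives a graph with $n$ left vertices, $n/T$ right vertices and left degree $2\le D\le\ell(T)^{O(1)}$. Every left set $S$ of size $O(n/(TD))$, for a suitable absolute constant, has at least $3D|S|/4$ neighbors. At least $D|S|/2$ of them receive exactly one edge from $S$. The map $P$ is the adjacency matrix modulo $2$. For $T=1$ we take the identity.

\subsection{Distance amplification}

Let $I:\F^b\to\Gamma^\Delta$ be an $\F$-linear code of relative distance at least $\delta$. For $N\ge b$, let $m$ be the least square with $mb\ge N$. Then $mb\le4N$, and $mb=(1+o(1))N$ as $N/b\to\infty$.

The \emph{Alon--Luby map} $\AL:\F^N\to(\Gamma^\Delta)^m$ pads its input with zeros and cuts it into $m$ blocks of $b$ bits. It encodes the $i$-th block with $I$ and writes the result on the star of the $i$-th left vertex of $G_{m,\Delta}$. Each right vertex outputs the contents of its star as one symbol.

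\begin{lemma}[\cite{AL96,GI05,KMRS15}]\label{lem:al}
Let $\theta>0$ and $\mu=4\sigma^2/\theta^2$.
\begin{enumerate}
\item If $\wt(x)>\mu N$, then more than a $\delta-\theta$ fraction of the symbols of $\AL(x)$ are nonzero.
\item If at most a $\delta/2-\theta$ fraction of the symbols of $\AL(x)$ are changed, then decoding each left star to a nearest codeword of $I$ recovers all but $\mu N$ bits of $x$.
\end{enumerate}
\end{lemma}
\begin{proof}
For the first item, let $T$ be the set of nonzero symbols, and suppose that its density is at most $\delta-\theta$. Every nonzero block sends at least a $\delta$ fraction of its edges into $T$. By Lemma~\ref{lem:sampler} there are at most $\sigma^2m/\theta^2$ such blocks, and they contain at most $\mu N$ bits. For the second item, let $T$ be the set of changed symbols. A wrongly decoded block sends at least a $\delta/2$ fraction of its edges into $T$, and the same count applies.
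\end{proof}

The binary version $\Amp_\Delta$ takes $I=J_{\Delta/64}$ and encodes each output symbol with $J_\Delta$. It is $64\Delta^2$-sparse. Its output length lies between $64^2N$ and $R_1N$, where $R_1=2^{14}$.

We also record the constant-degree step that leads to the Singleton bound.

\begin{lemma}\label{lem:singleton}
Fix $r\in(0,1)$, $0<\varepsilon<1-r$ and $\tau>0$. Let $W$ be a sufficiently long binary linear code of rate at least $1/(1+\varepsilon/4)$ and relative distance at least $\tau$. Composing $W$ with an explicit $O(1)$-sparse map gives a code over an alphabet of constant size, with rate at least $r$ and relative distance at least $1-r-\varepsilon$. A Boolean circuit of linear size and constant depth reduces decoding this code from a $(1-r-\varepsilon)/2$ fraction of errors to decoding $W$ from a $\tau$ fraction.
\end{lemma}
\begin{proof}
Take $\theta=\varepsilon/4$ and a constant $\Delta$ with $\mu<\tau$. Let $I$ be the Reed--Solomon code of length $\Delta$ and dimension $\lceil(r+\varepsilon/2)\Delta\rceil$ over the field of size $\Delta$. Its relative distance exceeds $1-r-\varepsilon/2$. The rate of $\AL\circ W$ is at least $(1-o(1))(r+\varepsilon/2)/(1+\varepsilon/4)\ge r$. The other claims follow from Lemma~\ref{lem:al}.
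\end{proof}

\section{Encoders of optimal size and depth}\label{sec:enc}

In this section we prove Theorem~\ref{thm:enc} and the encoding part of Theorem~\ref{thm:singleton}. All circuits here are XOR circuits. Fix the absolute constants
\[
\rho=\delta_0^2/2,\qquad R=R_1(128+3R_1).
\]

\begin{definition}
A \emph{$K$-booster} on $n$ bits is a linear map with between $n$ and $Rn$ outputs that sends every input of weight at least $n/K$ to an output of density at least $\rho$.
\end{definition}

A $K$-booster amplifies relative distance $1/K$ to a constant. When $K\ge n$, it is a good code. The proof of the theorem has two parts. The first handles inputs of sub-constant density, and the second handles all the remaining inputs.

\begin{lemma}\label{lem:light}
For every sufficiently large round $n$, there are $K^*=\ell(n)^{O(1)}$ and an explicit circuit of depth $5$, with $O(n)$ wires and at most $n$ outputs, that maps every $x\in\F^n$ with $0<\wt(x)\le n/K^*$ to a vector of weight at least $\rho n/2$.
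\end{lemma}

\begin{lemma}\label{lem:boost}
There is an absolute constant $C$ such that for all $k\ge2$, $K\ge2$ and round $n\ge64$, there is a $K$-booster on $n$ bits of depth at most $2k$ with at most $C\lambda_k(K)n$ wires. It can be constructed in time $\poly(n)\cdot\exp(\ell(K^{2^k})^{O(1)})$.
\end{lemma}

Both lemmas use the following compression step, which we also need in order to raise the rate.

\begin{lemma}\label{lem:cond}
Let $a=161$. For all round $L\ge4096$ and round $n\ge L^a$, there is a linear map $A:\F^n\to\F^{n/L}$ such that
\[
\wt(Ax)\ge\wt(x)/L^a\qquad\text{whenever }\wt(x)\le n/L^a.
\]
Its columns have weight at most $324$, and its rows have weight at most $L^a$. It can be constructed in time $\poly(n)+\exp(L^{O(1)})$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:enc} and of the encoding part of Theorem~\ref{thm:singleton}]
We may assume $k\le\alpha(n)$, since the circuit for $k=\alpha(n)$ serves for all larger $k$.

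First let $n$ be round and large, and let $k=O(\log^*n)$. Run the circuit of Lemma~\ref{lem:light} and the $K^*$-booster of Lemma~\ref{lem:boost} side by side. Together they have at most $(R+1)n$ outputs, and every nonzero input gives weight at least $\rho n/2$. The depth is at most $\max\{2k,5\}$, and there are $O(n\lambda_k(n))$ wires. Since $k+\log\log K^*=O(\log\log\log n)$, we have
\[
\ell\big((K^*)^{2^k}\big)=2^{O((\log\log\log n)^3)}=(\log n)^{o(1)}.
\]
The construction therefore takes polynomial time. Call this code $B_n$.

Now take any large $n$ and any constant $\eta>0$. Pad the message $x$ with zeros to a vector $x'$ of round length $n'\le64n$. Let $L\ge4096$ be a round constant with $64(R+1)/L\le\eta$, and let $A$ be the map of Lemma~\ref{lem:cond}. Encode $x$ as
\[
\big(x,\ B_{n'/L}(Ax')\big).
\]
The length is at most $(1+\eta)n$. If $\wt(x)>n'/L^a$, the first part has weight $\Omega(n)$. If $0<\wt(x)\le n'/L^a$, then $Ax'\ne0$, and the second part has weight $\Omega(n)$. The map $A$ is $O(1)$-sparse, so we fold it in. Taking $\eta\le1/r-1$ proves Theorem~\ref{thm:enc}. Taking $\eta=\varepsilon/4$ and folding in the map of Lemma~\ref{lem:singleton} proves the Singleton version.
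\end{proof}

\subsection{Proof of Lemma~\ref{lem:cond}}

Put $\Delta=L^{160}$, $\kappa=L^{-4}$ and $h=\Delta/(2L)$. We first find an $h\times\Delta$ matrix $H$, with columns of weight at most $162$, whose kernel has no nonzero vector of weight at most $\kappa\Delta$.

Choose each column as a sum of $162$ independent uniform unit vectors. If $s\le\kappa\Delta$ given columns add up to zero, then their $162s$ unit vectors can be split into equal pairs. There are at most $(162s)^{81s}$ pairings, so the probability of this event is at most
\[
(162s/h)^{81s}\le(324/L^3)^{81s}\le L^{-162s}.
\]
There are at most $L^{160s}$ sets of $s$ columns, and $\sum_{s\ge1}L^{-2s}<1$. Hence $H$ exists, and exhaustive search finds it in time $\exp(L^{O(1)})$.

Let $Ax$ list $H(x|_v)$ for all vertices $v$ on both sides of $G_{n/\Delta,\Delta}$. It has $2hn/\Delta=n/L$ coordinates and the stated row and column weights.

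Suppose that $x$ has density $\eta\le L^{-a}$. Call $v$ \emph{heavy} if $\wt(x|_v)>\kappa\Delta$. On each side, the heavy vertices have density at most $\eta/\kappa$. We have $\eta\le\kappa^2/4$ and $\sigma=L^{-8}\le\kappa/4$. By~\eqref{eq:mix}, the edges with two heavy endpoints therefore form at most an
\[
(\eta/\kappa)^2+\sigma\eta/\kappa\le\eta/2
\]
fraction of all edges. So at least half of the edges in the support of $x$ have an endpoint $v$ that is not heavy. Every such $v$ has $H(x|_v)\ne0$ and accounts for at most $\Delta$ edges. Thus $\wt(Ax)\ge\wt(x)/(2\Delta)\ge\wt(x)/L^a$. \qed

\subsection{Proof of Lemma~\ref{lem:light}}

We first construct boosters of depths one and two. The former is the Alon--Luby map with a degree that grows with $K$.

\begin{claim}\label{cl:one}
For all $N\ge1$ and $K\ge2$, there is an explicit $K^{O(1)}$-sparse $K$-booster on $N$ bits with at most $R_1N$ outputs.
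\end{claim}
\begin{proof}
Take $\theta=\delta_0/2$, and let $\Delta=K^{O(1)}$ be the least round number for which $\mu<1/K$ in Lemma~\ref{lem:al}. If $N<\Delta/64$, use $J_N$. Otherwise use $\Amp_\Delta$. An input of weight at least $N/K$ makes more than a $\delta_0/2$ fraction of the right symbols nonzero, and each of these is encoded with density at least $\delta_0$.
\end{proof}

\begin{claim}\label{cl:two}
There is a constant $c_1$ such that for all $K\ge2$ and round $n\ge64$, there is an explicit $K$-booster on $n$ bits of depth $2$, with at most $3R_1n$ outputs and at most $w_1(K)n$ wires, where $w_1(K)=\ell(K)^{c_1}$.
\end{claim}
\begin{proof}
We may assume $K\le n$. Let $D=\ell(K)^{c_0}$. For each power of two $T\le K$, the first layer computes $y_T=P_Tx\in\F^{n/T}$, where $P_T$ is the map of Fact~\ref{fact:crvw}. This takes $O(nD\log K)$ wires.

Suppose that $\wt(x)\ge n/K$. Choose the largest such $T$ for which $T=1$ or $\wt(x)\le n/(TD)$. Then $\wt(y_T)\ge\wt(x)$. By maximality, either $\wt(x)>n/(2TD)$, or $2T>K$ and so $\wt(x)>n/(2T)$. In both cases $y_T$ has density at least $1/(2D)$.

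Let $s=O(\log K)$ be the least power of two that is at least the number of values of $T$. Repeat each $y_T$ until it has length $\max\{n/T,n/s\}$, and concatenate the results. This needs only fan-out. The resulting vector has length between $n$ and $3n$, and density at least $1/(6Ds)$. The second layer applies Claim~\ref{cl:one} to it, using $n(Ds)^{O(1)}$ wires.
\end{proof}

We now prove Lemma~\ref{lem:light}. The booster of Claim~\ref{cl:two} is too expensive to apply to $x$ itself, so we compress $x$ first. Fact~\ref{fact:crvw} compresses enough, but it is also too expensive, by a much smaller factor. That factor is small enough for Lemma~\ref{lem:cond} to remove.

Let $L_2$ be the least round number that is at least $w_1(n)$, and put $D=\ell(L_2)^{c_0}$. Let $L_1$ be the least round number that is at least $\max\{D,4096\}$. Set
\[
K^*=324\,L_1^aL_2D=\ell(n)^{O(1)}.
\]
The circuit performs the following steps.
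\begin{enumerate}
\item Apply Lemma~\ref{lem:cond} with $L=L_1$. This takes at most $324n$ wires. Since $L_1=2^{O((\log\log\log n)^3)}$, the map is constructed in polynomial time.
\item Apply Fact~\ref{fact:crvw} with $T=L_2$. This takes at most $Dn/L_1\le n$ wires.
\item Apply Claim~\ref{cl:two} with $K=n$ to the remaining $n/(L_1L_2)$ bits. This takes two layers and at most $n$ wires.
\item Repeat the result as many whole times as fit into $n$ outputs. This takes at most $n$ wires and fills at least $n/2$ outputs.
\end{enumerate}
Suppose that $0<\wt(x)\le n/K^*$. The first step gives a nonzero vector of weight at most $324\,\wt(x)\le(n/L_1)/(L_2D)$. Hence the second step also gives a nonzero vector. The third step gives density at least $\rho$, and the fourth gives weight at least $\rho n/2$. \qed

\subsection{Proof of Lemma~\ref{lem:boost}}\label{sec:boost}

\subsubsection{Overview}

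We split the weights between $n/K$ and $n$ into $O(\lambda_k(K))$ ranges. For each range except the heaviest, we compress the input so much that a booster of depth $2k-2$ costs only $n$ wires. One more layer merges these branches. The heaviest range is handled in depth two. The constant $C$ must not grow with $k$, so we keep track of the dependence on $C$ throughout.

\subsubsection{The ranges}

Write $w_k(K)=C\lambda_k(K)$ for $k\ge2$. The function $w_1$ is as in Claim~\ref{cl:two}, which is the base of an induction on $k$. Fix $k\ge2$, and assume without loss of generality that $K\le n$.

Let $g(z)$ be the $a$-th power of the least round number that is at least $\max\{4096,w_{k-1}(z^2)\}$. Put $M=C^{6a^2}$ and $f=\lambda_{k-1}$.

\begin{claim}\label{cl:g}
If $C$ is a sufficiently large absolute constant, then every $z>M$ satisfies $g(z)<z$, and satisfies either $g(z)\le M$ or $g(g(z))\le f(z)$.
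\end{claim}
\begin{proof}
For $k=2$ we have $g(z)=\ell(z)^{O(1)}$ and $g(g(z))=2^{O((\log\log\log z)^3)}$, with constants independent of $C$. Both assertions hold for large $z$.

For $k\ge3$, inequality~\eqref{eq:square} gives $g(z)\le(128Cf(z))^a$ for all $z\ge4$. Since $f(z)\le\lceil\log z\rceil$, this is less than $z$ when $z>M$. Put $v=f(z)$. If $v<C^{2a}$, then $g(z)\le M$. Otherwise $g(z)\le v^{2a}$, and
\[
g(g(z))\le\big(128C\lceil2a\log v\rceil\big)^a\le\sqrt v\,\big(128\lceil2a\log v\rceil\big)^a\le v.\qedhere
\]
\end{proof}

Let $s=2\lambda_k(K)$ and $M'=M(64Rs)^a$. Start from $K_0=K$. As long as $K_i>M'$, let $L_i$ be the least round number that is at least
\[
\max\{4096,\ Rs,\ w_{k-1}(K_i^2)\},
\]
and put $K_{i+1}=L_i^a$. Either $K_{i+1}=g(K_i)$, or $K_{i+1}\le(64Rs)^a\le M'$. In both cases $K_{i+1}<K_i$.

Let $t$ be the first index with $K_t\le M'$. We claim that $t\le s$. Otherwise $K_0,\dots,K_s$ all exceed $M'$, and Claim~\ref{cl:g} gives $K_{i+2}\le f(K_i)$ for $i\le s-2$. Then $K_s$ is at most the $\lambda_k(K)$-fold iterate of $f$ on $K$. That iterate is at most $1$, a contradiction.

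\subsubsection{The construction}

If $t=0$, we use the booster of Claim~\ref{cl:two}. Otherwise $n\ge K>M'\ge s$, and the circuit has four parts.
\begin{enumerate}
\item For each $i<t$, branch $i$ applies Lemma~\ref{lem:cond} with $L=L_i$. This is allowed because $L_i^a<K_i\le n$. It then applies a $K_i^2$-booster of depth at most $2k-2$ to the $n/L_i$ resulting bits. The branch has at most $Rn/L_i\le n/s$ outputs.
\item Let $m=\lceil n/s\rceil$. Bring each branch output to length $m$ by repeating it as many whole times as fit and padding with zeros. This needs only fan-out, and at most halves its density. Add zero vectors until there are $s$ branches. At each of the $m$ positions, encode the $s$ bits found there with $J_s$. This is one layer, with between $64n$ and $128n$ outputs and at most $128sn$ wires.
\item In parallel, apply the $M'$-booster of Claim~\ref{cl:two} to the input.
\item Concatenate the outputs of parts 2 and 3. Fold in a booster from Claim~\ref{cl:one}, whose parameter is an absolute constant chosen below.
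\end{enumerate}
The depth is at most $2k$. The concatenation has length between $n$ and $(128+3R_1)n$, so the final length is between $n$ and $Rn$.

\subsubsection{Distance and size}

Let $\wt(x)\ge n/K$. If $\wt(x)\ge n/M'$, then part 3 has output weight at least $\rho n$. Otherwise there is $i<t$ with
\[
n/K_i\le\wt(x)<n/K_{i+1}=n/L_i^a.
\]
The compressed vector in branch $i$ then has weight at least $n/(K_iL_i^a)\ge(n/L_i)/K_i^2$. So this branch has output density at least $\rho$, and part 2 has output density at least $\rho\delta_0/2$. In either case, the density of the concatenation is at least an absolute constant that does not depend on $C$ or $k$. We choose the parameter in part 4 accordingly, and the final density is at least $\rho$.

Each branch has at most $324n+w_{k-1}(K_i^2)n/L_i\le325n$ wires. Folding multiplies the wires of parts 2 and 3 by at most an absolute constant. The total, also when $t=0$, is therefore
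\[
O\big(s+w_1(M')\big)\cdot n.
\]
Since $M'=(Cs)^{O(1)}$ and $w_1(z)=z^{o(1)}$, we have $w_1(M')=O(\sqrt{Cs})$. The total is thus $O(\sqrt C\,\lambda_k(K))n$, with an absolute implied constant. For large $C$, this is at most $C\lambda_k(K)n$.

Finally, the $L_i$ are distinct round numbers, so the recursive calls have total input length at most $n/2$. The parameter of a call is at most the square of its parent's parameter. Hence every use of Lemma~\ref{lem:cond} has $L\le\ell(K^{2^k})^{O(1)}$, which gives the stated running time. \qed

\section{Decoders of almost-linear size}\label{sec:dec}

In this section we prove Theorems~\ref{thm:dec} and~\ref{thm:lin} and the decoding part of Theorem~\ref{thm:singleton}. All circuits here are explicit Boolean circuits of polylogarithmic depth. The depth bounds follow directly from the descriptions, and we do not repeat them.

We first assume that a short linear \emph{sketch} $Sx$ of the message is available without errors. The first lemma corrects a sub-constant fraction of errors at linear cost. The second uses it as an inner code on an expander of large degree.

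\begin{lemma}\label{lem:sparse}
There is a constant $p\ge1$ such that for every sufficiently large round $n$, there are a linear map $S_n$ from $n$ bits to at most $n/\log n$ bits, and a circuit $Q_n$, with
\[
Q_n(S_ne)=e\qquad\text{whenever }\wt(e)\le n/(\log n)^p.
\]
Both $S_n$ and $Q_n$ have circuits of size $O(n)$.
\end{lemma}

\begin{lemma}\label{lem:stage}
Let $B\le n$ be sufficiently large round numbers. There is a linear map $S$ from $n$ bits to at most $2n/\log B$ bits with the following property. Given $Sx$ and any $y$ with
\[
\wt(x+y)\le\frac{n}{2(\log B)^{2p}},
\]
a circuit outputs $y'$ with $\wt(x+y')\le B^{-1/20}n$. This circuit and the circuit for $S$ have size $O(n)$, with an absolute implied constant.
\end{lemma}

These lemmas are proved in Sections~\ref{sec:sparse} and~\ref{sec:stage}. We first derive the theorems from them.

\begin{proposition}\label{prop:sketch}
There are constants $\gamma>0$ and $K_0$ such that whenever $K_0\le K\le\log n$, there is a linear sketch $S$ of length $O(n/K^\gamma)$ for which a circuit recovers $x\in\F^n$ from $Sx$ and any $y$ with $\wt(x+y)\le n/K$. This circuit and the circuit for $S$ have size $O(n(1+\log^*n-\log^*K))$.
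\end{proposition}
\begin{proof}
By padding with zeros, we may assume that $n$ is round. Put $\gamma=1/(3p)$ and $K_1=K$. Given $K_i$, let $B_i$ be the largest round number with $2(\log B_i)^{2p}\le K_i$, and put $K_{i+1}=B_i^{1/20}$. If $K_0$ is large enough, then
\[
\log B_i\ge K_i^\gamma,\qquad K_{i+1}\ge2^{K_i^\gamma},\qquad K_{i+1}^\gamma\ge2K_i^\gamma,\qquad K_{i+2}\ge2^{K_i}.
\]
As long as $B_i<n$, apply Lemma~\ref{lem:stage} with $B=B_i$. This lowers the density of errors from at most $1/K_i$ to at most $1/K_{i+1}$. After $O(1+\log^*n-\log^*K)$ stages we reach $B_i\ge n$. The density is then at most $(\log n)^{-p}$. For the current word $y$, Lemma~\ref{lem:sparse} recovers the remaining error from $S_ny+S_nx$.

The sketch consists of the sketches of all these stages. Its length is at most $\sum_i2n/K_i^\gamma+n/\log n=O(n/K^\gamma)$.
\end{proof}

It remains to protect the sketch.

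\begin{proposition}\label{prop:code}
Let $R_2=2R_1$ and $\delta_1=\delta_0^2$. For every $n\ge1$ there is a linear code $E_n$ of dimension $n$ and length at most $R_2n$ that is encoded, and decoded from $\delta_1n$ errors, by circuits of size $O(n(1+\log^*n))$.
\end{proposition}
\begin{proof}
For $n$ below a sufficiently large constant, take $J_n$. Its distance is at least $64\delta_0n>2\delta_1n$.

For larger $n$, put $n'=\lfloor n/R_2\rfloor$. Choose a constant $K$ so that the sketch in Proposition~\ref{prop:sketch} has at most $n'$ bits, and pad it to that length. Define
\[
E_n(x)=\Amp_\Delta\big(x,\ E_{n'}(Sx)\big),
\]
for a constant $\Delta$ chosen below. The argument of $\Amp_\Delta$ has length between $n$ and $2n$. So the output has length between $64^2n$ and $R_2n$.

Suppose that at most $\delta_1n$ bits are changed. We decode each copy of $J_\Delta$ to a nearest codeword. The fraction that are decoded wrongly is at most $2\delta_1/(64^2\delta_0)\le\delta_0/4$. Now apply Lemma~\ref{lem:al} with $\theta=\delta_0/4$. If $\Delta$ is large enough, it recovers $(x,E_{n'}(Sx))$ with at most
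\[
\min\{n/K,\ \delta_1n/(2R_2)\}\le\min\{n/K,\ \delta_1n'\}
\]
errors, using $O(n)$ gates. We decode $Sx$ recursively, and then recover $x$ by Proposition~\ref{prop:sketch}. The sizes of both circuits satisfy $T(n)\le T(n')+O(n\log^*n)$, which gives the bound.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:dec} and~\ref{thm:lin} and of the decoding part of Theorem~\ref{thm:singleton}]
Suppose that the sketch for the parameter $K$ has at most $n'$ bits. The code
\[
x\mapsto\big(x,\ E_{n'}(Sx)\big)
\]
has length at most $n+R_2n'$ and corrects $\min\{n/K,\delta_1n'\}$ errors.

For a constant $\eta>0$, take $n'=\lfloor\eta n/R_2\rfloor$ and a large constant $K$. The rate is at least $1/(1+\eta)$, and the code corrects a constant fraction of errors with circuits of size $O(n\log^*n)$. This proves Theorem~\ref{thm:dec}. With $\eta=\varepsilon/4$, Lemma~\ref{lem:singleton} gives the Singleton version.

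For Theorem~\ref{thm:lin}, take $K=\log^{(j)}n$ and $n'=\lceil n/\log^*n\rceil$. For large $n$, the sketch fits into $n'$ bits and $n/K\le\delta_1n'$. Since $\log^*n-\log^*K=O(j)$ and $n'\log^*n'=O(n)$, both circuits have size $O(n)$.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:sparse}}\label{sec:sparse}

\subsubsection{Overview}

The sketch applies the parity-check map of an expander code $O(\log\log n)$ times. The lengths decrease geometrically, so the total cost is linear. The result is short enough to sort, which turns it into a list of addresses. We then invert the maps one at a time. All intermediate vectors are so sparse that we can afford polylogarithmically many gates for each nonzero bit.

This yields the support of $e$ as a list, but we need $e$ as a string of $n$ bits, and sorting $n$ records would cost too much. We therefore compute, still on lists, a short vector from which a fixed circuit of linear size produces $e$.

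\subsubsection{One level of compression}

By the Gilbert--Varshamov bound, there is a constant $\kappa>0$ such that for all large round $\Delta$, some linear map $H:\F^\Delta\to\F^{\Delta/128}$ is injective on the vectors of weight at most $\kappa\Delta$. Fix such a $\Delta$ with $\sigma^2\le\kappa^2/8$, and fix $H$. For round $N\ge\Delta$, define two maps using the graph $G_{N/\Delta,\Delta}$.
\begin{itemize}
\item The linear map $A:\F^N\to\F^{N/64}$ lists $H(e|_v)$ for all vertices $v$ on both sides. It satisfies $\wt(Ae)\le\Delta\,\wt(e)$.
\item The nonlinear map $X:\F^{N/64}\to\F^N$ reads one block $u_v$ for each vertex $v$. It places on the star of $v$ the unique vector of weight at most $\kappa\Delta$ whose image under $H$ is $u_v$, or zero if there is none. It outputs the sum of these vectors. We write $X^{\rm left}$ and $X^{\rm right}$ for the sums over one side.
\end{itemize}
Both maps have circuits of size $O(N)$, and both send zero to zero.

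\begin{claim}\label{cl:rounds}
Let $\wt(e)\le\kappa^2N/2$. Each of the following procedures alternates between the left and right sides, and finishes within $O(\log N)$ rounds.
\begin{enumerate}
\item \emph{Inversion.} Given $Ae$, start from $\hat e=0$, and in each round add $X^{\rm side}(Ae+A\hat e)$ to $\hat e$. At the end, $\hat e=e$.
\item \emph{Assignment.} Given $e$, in each round let every vertex on the current side that meets at most $\kappa\Delta$ unassigned edges of the support of $e$ take all of them. At the end, all these edges are assigned. If $u_v$ is the image under $H$ of the indicator of the edges taken by $v$, then $X(u)=e$ and $\wt(u)\le\Delta\,\wt(e)$.
\end{enumerate}
All vectors that occur have weight at most $(2\Delta/\kappa)\,\wt(e)$.
\end{claim}
\begin{proof}
In each procedure we track a set of edges. For inversion it is the support of $e+\hat e$, and for assignment it is the set of unassigned edges of the support. Call a vertex on the current side \emph{overloaded} if it meets more than $\kappa\Delta$ tracked edges. A round clears the star of every vertex on that side that is not overloaded. After the round, all tracked edges therefore lie in the stars of the overloaded vertices.

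In the first round, the overloaded vertices have density at most $\wt(e)/(\kappa N)\le\kappa/2$. If their density is $\beta\le\kappa/2$ in one round, then by Lemma~\ref{lem:sampler} it is at most $4\sigma^2\beta/\kappa^2\le\beta/2$ in the next. So the tracked set always has at most $\wt(e)/\kappa$ edges, and it is empty after $O(\log N)$ rounds. The bound on the weights follows.

In the assignment, a vertex takes a nonempty set at most once, because afterwards it meets no unassigned edge. That set has at most $\kappa\Delta$ edges, so $X$ reproduces it from $u_v$. At most $\wt(e)$ vertices take a nonempty set, which bounds $\wt(u)$.
\end{proof}

\subsubsection{Computing on lists}

Let $t,N\le n$. A \emph{$t$-list} represents a vector in $\F^N$ of weight at most $t$ by $t$ records. Each record is either blank or holds a distinct position in the support, and every position in the support appears. Batcher's network~\cite{Bat68} sorts $O(t)$ records of $O(\log n)$ bits with $t\cdot\poly\log n$ gates. It follows that there is a constant $c_2\ge1$, independent of $p$, for which the following hold when $n$ is large.
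\begin{itemize}
\item One round of either procedure in Claim~\ref{cl:rounds} can be performed on $t$-lists with $t(\log n)^{c_2}$ gates, provided that all vectors involved have weight at most $t$.

Indeed, the round consists of a constant number of steps, each of which adds two vectors or applies a fixed function at every vertex. Each such function maps zero to zero, so only vertices that receive a record matter. We address each record to its position or to its vertices, using Fact~\ref{fact:exp}, and sort by address. Each group of records with the same address has constant size and is consecutive, so it can be processed locally. We then sort the blanks to the end and keep the first $t$ records.

\item A vector in $\F^N$ of weight at most $t$ can be converted from a string to a $t$-list, or back, with $(N+t)(\log n)^{c_2}$ gates.

To make the list, attach addresses to the nonzero bits and sort. To make the string, sort the list together with one marker for each of the $N$ positions. Each marker checks whether a record with its address is next to it. Then sort the markers to the front, in order.
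\end{itemize}

\subsubsection{The circuit}

Let $h$ be least with $64^h\ge(\log n)^{c_2}$, and put $n_i=n/64^i$. The sketch $S_n$ applies $A$ successively at lengths $n_0,\dots,n_{h-1}$. It has $n_h\le n/(\log n)^{c_2}$ outputs, and its size is $\sum_iO(n_i)=O(n)$.

Since $\Delta$ is constant, $\Delta^h\le(\log n)^{c_3}$ for a constant $c_3$ that does not depend on $p$. Put
\[
t=\left\lceil\frac{2\Delta^{h+1}}{\kappa}\cdot\frac{n}{(\log n)^p}\right\rceil.
\]
Choose $p$ so large that $t\le\kappa^2n_h/2$ and $t(\log n)^{c_2+2}\le n$ for all large $n$. Suppose that $\wt(e)\le n/(\log n)^p$. Write $e_0=e$ and $e_i=Ae_{i-1}$, so that $S_ne=e_h$. The circuit $Q_n$ proceeds as follows.
\begin{enumerate}
\item Convert $e_h$ to a $t$-list.
\item Use inversion to compute lists for $e_{h-1},\dots,e_0$.
\item Put $u_0=e_0$. For $i=1,\dots,h$, use assignment to compute a list for a vector $u_i\in\F^{n_i}$ with $X(u_i)=u_{i-1}$.
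\item Convert $u_h$ to a string.
\item Apply $X$ to strings $h$ times, obtaining $u_{h-1},\dots,u_0=e$.
\end{enumerate}
Both $e_i$ and $u_i$ have weight at most $\Delta^i\wt(e)$. By the choice of $t$, Claim~\ref{cl:rounds} applies at every level and no list overflows.

Steps 1 and 4 use $O((n_h+t)(\log n)^{c_2})=O(n)$ gates. Steps 2 and 3 consist of $O(h\log n)$ rounds, and use $O(t(\log n)^{c_2+2})=O(n)$ gates. Step 5 uses $\sum_iO(n_i)=O(n)$ gates. \qed

\subsection{Proof of Lemma~\ref{lem:stage}}\label{sec:stage}

Place the $n$ bits on the edges of $G_{n/B,B}$. Let $Sx$ list $S_B(x|_v)$ for all $2n/B$ vertices $v$, where $S_B$ is the map of Lemma~\ref{lem:sparse}. The sketch has length at most $2n/\log B$, and its circuit has size $(2n/B)\cdot O(B)=O(n)$.

The decoder makes two passes, first over the left vertices and then over the right vertices. At a vertex $v$, it adds
\[
Q_B\big(S_B(y|_v)+S_B(x|_v)\big)
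\]
to the current contents $y|_v$ of the star. This takes $O(n)$ gates in total. Put $\kappa_B=(\log B)^{-p}$. The star of $v$ becomes correct if it contained at most $\kappa_BB$ errors.

Initially the errors have density at most $\kappa_B^2/2$. So the set $T$ of left vertices with more than $\kappa_BB$ errors has density $\beta\le\kappa_B/2$. After the first pass, all errors lie in the stars of $T$. By Lemma~\ref{lem:sampler}, the right vertices that now see more than $\kappa_BB$ errors have density at most
\[
\frac{4\sigma^2\beta}{\kappa_B^2}\le2B^{-1/10}(\log B)^p\le B^{-1/20},
\]
provided that $B$ is large. After the second pass, all errors lie in the stars of these vertices. \qed

\section{Open Questions}\label{sec:open}

\begin{itemize}
\item Does some good code have a decoding circuit of linear size? Each of our $O(\log^*n)$ stages reads and rewrites all $n$ bits, and we do not know how to share this work between stages.
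\item Can one code have both an encoding circuit of size $O(n)$ and a decoding circuit of size $O(n\log^*n)$?
\item Can the bounds of~\cite{GHKPV13} be met explicitly at depths $2$, $3$ and $4$? Claim~\ref{cl:two} gives $n\cdot2^{O((\log\log n)^3)}$ wires at depth $2$. Omitting the first step in the proof of Lemma~\ref{lem:light} gives $n\cdot2^{O((\log\log\log n)^3)}$ wires at depth $4$.
\end{itemize}

\end{document}
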